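\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\cs}{{\mathcal S}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\susp}{\operatorname{susp}}
\newcommand{\pr}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\title{The Topological Complexity of Finding\\ the Roots of a Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Summary}

Smale asked how many branchings an algorithm needs in order to approximate all roots of a complex polynomial of degree $n$. Vassiliev showed that this number lies between $n-D(n)$ and $n-1$, where $D(n)$ is the least digit sum of $n$ in a prime base. These bounds agree only for prime powers. We prove that $n-D(n)$ is the exact answer for every $n$. We also compute the Schwarz genus of the root covering over every open stratum of the stratification by multiplicities, for points in $\C$ and, more generally, in $\R^d$.

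\section{Root multiplicities and the complexity of root finding}

\subsection{The objects of study and the main problem}

Fix $n\geq2$ and identify a monic complex polynomial of degree $n$ with its vector of coefficients. The map
$$\chi:\C^n\to\C^n,\qquad \chi(z)=(x-z_1)\cdots(x-z_n),$$
induces a homeomorphism $\C^n/\cs_n\cong\C^n$. The multiplicities of the roots divide the target into strata, indexed by the number partitions of $n$.

Arnol'd \cite{Ar70} turned to these strata as a source of invariants of the roots, regarded as an algebraic function of the coefficients. Kozlov \cite[Chapters 1 and 3]{Ko01} studied their homology by means of resonances and of quotients of order complexes. We shall use such a quotient to settle a question which lies behind this theory: into how many pieces must the space of polynomials be cut before the roots become single-valued?

Let $Q$ be the set of monic polynomials of degree $n$ whose coefficients have modulus at most $1$, and let $\|\cdot\|$ be the maximum norm on $\C^n$.

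\begin{df}[Smale, \cite{Sm87}]
An {\bf $\varepsilon$-algorithm} is a program in the form of a finite rooted binary tree. Starting from real constants and the real and imaginary parts of the coefficients, it performs the four arithmetic operations, and it branches on tests $h\geq0$, where $h$ has already been computed. For each $f\in Q$ it must reach a leaf without dividing by zero and print some $\xi\in\C^n$, such that $\|\xi-z\|<\varepsilon$ for some $z\in\chi^{-1}(f)$.

Let $\tau(n,\varepsilon)$ be the least number of branching nodes in an $\varepsilon$-algorithm. The {\bf topological complexity} of root finding is $\tau(n)=\sup_{\varepsilon>0}\tau(n,\varepsilon)$.
\end{df}

\begin{df}[Schwarz, \cite{Sc66}]
Let a finite group $G$ act freely on a metrizable space $X$. The {\bf genus} of $X\to X/G$ is the least number of open sets which cover $X/G$ and over each of which there is a continuous section. Equivalently, it is the least $g$ for which there is a $G$-map from $X$ to the $g$-fold join $G^{*g}$.
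\end{df}

Let $F(\R^d,m)$ be the space of ordered $m$-tuples of distinct points of $\R^d$. Smale proved that $\tau(n)+1$ is at least the genus of $F(\C,n)\to F(\C,n)/\cs_n$, and deduced a logarithmic lower bound. For a prime $p$, let $D_p(n)$ be the sum of the digits of $n$ in base $p$, and set $D(n)=\min_pD_p(n)$.

\begin{thm}[Vassiliev, \cite{Va88,Va94}]
We have $n-D(n)\leq\tau(n)\leq n-1$.
\end{thm}

This determines $\tau(n)$ exactly when $n$ is a prime power.

\medskip
\noindent{\bf The Main Problem.} {\it Determine $\tau(n)$, and the genus of $F(\C,n)\to F(\C,n)/\cs_n$, for all $n$.}
\medskip

De Concini, Procesi and Salvetti \cite{DPS04} showed that the genus is $5$ for $n=6$. Arone \cite{Aro06} proved that it is less than $n$ whenever $n$ is neither a prime power nor twice a prime power. His calculation involves the action of $\cs_n$ on the partition lattice, the same action whose orbit complex is shown to be collapsible in \cite[Section 3.4]{Ko01}. For configurations in $\R^d$ see \cite{Ka09,KV11,BLZ15}.

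To our knowledge, the upper bounds obtained so far rest on the first obstruction and save a single open set. They also concern polynomials without multiple roots, whereas an algorithm has to work across all the strata.

\subsection{Formulation of the main theorems}

\begin{thm}\label{main}
For every $n\geq2$ we have
$$\tau(n)=n-D(n).$$
More precisely, $\tau(n,\varepsilon)\leq n-D(n)$ for all $\varepsilon>0$, with equality for all sufficiently small $\varepsilon$.
\end{thm}

\begin{exam}
We get $\tau(6)=4$ and $\tau(10)=8$. The smallest $n$ with $D(n)=3$ is $15$, and $\tau(15)=12$.
\end{exam}

Now let $\lambda$ be a number partition with $l$ parts, whose distinct parts occur $m_1,\dots,m_k$ times. The open stratum of type $\lambda$ in the symmetric product of $\R^d$ is $F(\R^d,l)/G_\lambda$, where $G_\lambda=\cs_{m_1}\times\dots\times\cs_{m_k}$.

\begin{thm}\label{strata}
For every $d\geq2$ and every $\lambda$, the genus of the covering $F(\R^d,l)\to F(\R^d,l)/G_\lambda$ equals
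\begin{equation}\label{genus}
1+(d-1)\max_{p\ \rm prime}\ \sum_{i=1}^k\bigl(m_i-D_p(m_i)\bigr).
\end{equation}
In particular, the genus of $F(\R^d,n)\to F(\R^d,n)/\cs_n$ is $(d-1)(n-D(n))+1$.
\end{thm}

In both theorems the new assertion is the upper bound. The lower bounds follow the arguments of Smale and Vassiliev; for general $d$ see also \cite{Ka09,BLZ15}.

Several of our tools are borrowed. The cells go back to Fox and Neuwirth \cite{FN62} and Fuchs \cite{Fu70}, and we use them in the form given by Bj\"orner and Ziegler \cite{BZ92}. Proposition~\ref{young} is Vassiliev's construction, applied to several groups of roots at once. It is classical that a stable Euler class is a complete obstruction in the metastable range, see \cite{CJ98,KW07}. The idea of killing an obstruction by subgroups of coprime indices is due to \"Ozaydin \cite{Oz87}; compare \cite{BZ14}. We apply that idea to all obstructions at once. Multiple roots call for two further ingredients, Theorem~\ref{vanish} and Proposition~\ref{transfer}.

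\medskip
\noindent The material is arranged as follows.

\smallskip
\noindent{\bf Section \ref{s2}.} We replace $\C^n$ by an order complex and solve the problem equivariantly for each Young subgroup.

\smallskip
\noindent{\bf Section \ref{s3}.} We show that the relevant cohomology of the quotient complex vanishes in degrees $n$ and higher, although this complex has dimension $2n-2$.

\smallskip
\noindent{\bf Section \ref{s4}.} We combine the solutions for the Young subgroups and construct the algorithm.

\smallskip
\noindent{\bf Section \ref{s5}.} We prove Theorem~\ref{strata} and finish the proof of Theorem~\ref{main}.

\smallskip
\noindent The results which we quote are stated in the Appendix.

\section{The complex of lexicographic cells}\label{s2}

\subsection{The cells and their links}

Let $\Pi_n$ be the lattice of set partitions of $[n]=\{1,\dots,n\}$, where $\rho\leq\rho'$ means that $\rho$ refines $\rho'$. The Young subgroup $\cs_\rho$ consists of the permutations which preserve each block of $\rho$. The group $\cs_n$ acts on $\C^n$ by $(\gamma z)_i=z_{\gamma^{-1}(i)}$.

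Divide $\C$ into five convex sets: the half-planes $\re w>0$ and $\re w<0$, the two open halves of the imaginary axis, and the origin.

\begin{df}
A {\bf cell} is a nonempty subset of $\C^n$ obtained by prescribing, for all $i<j$, which of the five sets contains $z_i-z_j$. Its {\bf columns} are the classes of indices with equal $\re z_i$, and its {\bf clusters} are the classes of indices with equal $z_i$. The partition of $[n]$ into the clusters of a cell $\sigma$ is denoted $\rho_\sigma$.
\end{df}

Cells are relatively open convex cones. Write $\sigma'\leq\sigma$ if each set prescribed by $\sigma'$ lies in the closure of the corresponding set prescribed by $\sigma$. By convexity, the closure of $\sigma$ is the union of the cells $\sigma'\leq\sigma$. Let $P$ be the resulting poset and let $T=\Delta(P)$ be its order complex. The stabilizer of $\sigma$ is $\cs_{\rho_\sigma}$, and it fixes the closure of $\sigma$ pointwise.

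Every orbit of cells has one member on which $z_1,\dots,z_n$ increase weakly in the lexicographic order of $(\re,\im)$. This member is determined by the sets
$$I=\{i\mid\re z_i=\re z_{i+1}\},\qquad J=\{i\mid z_i=z_{i+1}\},\qquad J\subseteq I\subseteq[n-1],$$
and we call it $\sigma_{I,J}$. It has codimension $|I|+|J|$. Its stabilizer is the group $W_J$ generated by the transpositions $(i,i+1)$ with $i\in J$.

Choose, equivariantly, a point $b(\sigma)\in\sigma$ with coordinate sum zero in every cell, and extend linearly to a map $b:T\to\C^n$.

\begin{lm}\label{link}
If $\sigma$ has codimension $c$, then $\bigl(\Delta(P_{\geq\sigma})\setminus\Delta(P_{>\sigma})\bigr)/\cs_{\rho_\sigma}$ is homeomorphic to $\R^c$.
\end{lm}

\pr Intersect all cells with $V=\{z\mid\sum z_i=0\}$, so that the minimal cell becomes the origin. For any other cell $\sigma$, the point $-b(\sigma)$ lies outside the closure of $\sigma$. Hence each point of $\sigma$ is uniquely the sum of a positive multiple of $b(\sigma)$ and a point of the relative boundary of $\sigma$. By induction, the cones spanned by the chains of nonminimal cells form a complete simplicial fan in $V$.

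Take such a chain in $P_{\leq\sigma}$ which spans the linear hull of $\sigma$. The star of its cone projects to a complete simplicial fan in $N=V/\operatorname{span}\sigma$, whose cones correspond to the chains of $P_{>\sigma}$. So $\Delta(P_{\geq\sigma})\setminus\Delta(P_{>\sigma})$ is $\cs_{\rho_\sigma}$-homeomorphic to $N$. As a representation, $N$ is the sum of a trivial part and of one space $\{z\in\C^B\mid\sum z_i=0\}$ for each cluster $B$. The elementary symmetric functions identify the quotient of the latter space with $\C^{|B|-1}$. \qed

\subsection{Listings and sections}

A permutation $\ell$ lists the coordinates of $z$ as $z\ell=(z_{\ell(1)},\dots,z_{\ell(n)})$. An approximate answer need not distinguish between roots which are close to each other. We therefore consider the sets of cosets
$$L(\rho)=\cs_\rho\backslash\cs_n.$$
For $\rho\leq\rho'$ there is a projection $L(\rho)\to L(\rho')$. Left multiplication by $\gamma\in\cs_n$ is a bijection $L(\rho)\to L(\gamma\rho)$, and it is the identity if $\gamma\in\cs_\rho$.

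\begin{df}
{\rm(1)} A {\bf clustered space} is an $\cs_n$-space $Z$ with an equivariant function $t\mapsto\rho(t)\in\Pi_n$, such that all the sets $Z_\rho=\{t\mid\rho(t)\leq\rho\}$ are closed.

{\rm(2)} Let $\Phi$ be a functor from nonempty finite sets to spaces, and let $Y$ be a subgroup of $\cs_n$. A {\bf $Y$-section} of $\Phi$ over $Z$ is a $Y$-equivariant choice of points $s(t)\in\Phi(L(\rho(t)))$, such that for every $\rho$ the map $Z_\rho\to\Phi(L(\rho))$ obtained by projection is continuous. An $\cs_n$-section is called a {\bf section}.
\end{df}

We need two clustered spaces.

\smallskip
\noindent(1) For $r>0$, let $\C^n_r$ be $\C^n$ together with the partition $\rho_r(z)$ generated by the pairs $i,j$ with $|z_i-z_j|<r$.

\smallskip
\noindent(2) For $t\in T$, let $\rho(t)=\rho_\sigma$, where $\sigma$ is the least cell in the support of $t$. A section over $T$ amounts to an equivariant family of continuous maps $s_c:c\to\Phi(L(\rho_{\min c}))$, one for each closed simplex $c$, such that the restriction of $s_c$ to a face $c'$ is the projection of $s_{c'}$. Note that the stabilizer of $c$ acts trivially both on $c$ and on the target of $s_c$.

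\begin{lm}\label{pull}
If $\Phi$ has a $Y$-section over $T$, then it has one over $\C^n_r$ for every $r>0$.
\end{lm}

\pr It suffices to find a continuous equivariant map $\varphi:\C^n\to T$ with $\rho(\varphi(z))\leq\rho_r(z)$, since we can then compose with $\varphi$ and project.

For $u>0$ define a cell $\sigma_u(z)$ as follows. Its columns are the classes of the equivalence relation generated by $|\re(z_i-z_j)|\leq u$, ordered by real parts. Within each column, its clusters are the classes of the relation generated by $|\im(z_i-z_j)|\leq u$, ordered by imaginary parts. When $u$ grows, columns and clusters can only merge, and $\sigma_u(z)$ decreases in $P$.

Put $\eta=r/2n$. Let the barycentric coordinate of $\varphi(z)$ at $\sigma$ be the proportion of those $u\in(0,\eta)$ for which $\sigma_u(z)=\sigma$. The cell $\sigma_u(z)$ depends only on which of the numbers $\re(z_i-z_j)$ and $\im(z_i-z_j)$ exceed $u$, so $\varphi$ is continuous. If $i$ and $j$ share a cluster of $\sigma_u(z)$ with $u<\eta$, then $|z_i-z_j|<2n\eta=r$. \qed

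\subsection{Sections for Young subgroups}

Our main functor is the $g$-fold join $\Phi_g(S)=S^{*g}$. A point of $\Phi_g(S)$ consists of nonnegative weights $w_1,\dots,w_g$ with sum $1$, and of a label in $S$ for each {\it color} $i$ with $w_i>0$. This space is $(g-2)$-connected.

\begin{prop}\label{young}
Let $Y$ be the Young subgroup of a partition of $[n]$ with blocks $B_1,\dots,B_k$. If $g\geq n-k+1$, then $\Phi_g$ has a $Y$-section over $T$.
\end{prop}

\pr Color a cell $\sigma$ by the sum, over all $a\in[k]$, of the number of its columns which meet $B_a$. This sum lies between $k$ and $n$, so at most $g$ colors are used. Label $\sigma$ by the element of $L(\rho_\sigma)$ which lists first $B_1$ in lexicographic order, then $B_2$ in lexicographic order, and so on. Ties occur only within clusters, so the label is well defined.

Suppose that $\sigma'\leq\sigma$ have the same color. Then their columns induce the same partition on every $B_a$, and a lexicographic order of $B_a$ for $\sigma$ is also one for $\sigma'$. Thus the label of $\sigma$ projects to the label of $\sigma'$. It follows that colors and labels define, on each simplex $c$, a simplicial map to $\Phi_g(L(\rho_{\min c}))$. These maps are compatible and $Y$-equivariant. \qed

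\section{A vanishing theorem for the quotient complex}\label{s3}

\subsection{Formulation of the theorem}

Let $\Psi$ be a functor from nonempty finite sets to abelian groups. Let $C^j(\Psi)$ be the group of $\cs_n$-equivariant functions which assign to each $j$-simplex $c$ of $T$ an element of $\Psi(L(\rho_{\min c}))$. The coboundary is the usual alternating sum, in which the values on the faces of $c$ are first projected to $\Psi(L(\rho_{\min c}))$. Denote the cohomology by $H^j(\Psi)$.

\begin{thm}\label{vanish}
For every $\Psi$ and every $j\geq n$ we have $H^j(\Psi)=0$.
\end{thm}

\subsection{An auxiliary lemma on sorting}

Fix $I\subseteq[n-1]$. Suppose that signs $\epsilon(J,i)=\pm1$ are given for $J\subseteq I$ and $i\in I\setminus J$, such that
\begin{equation}\label{signs}
\epsilon(J,i)\,\epsilon(J\cup i,j)=-\epsilon(J,j)\,\epsilon(J\cup j,i).
\end{equation}
Let $K_I$ be the cochain complex
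$$K_I^a=\bigoplus_{J\subseteq I,\ |J|=a}\Psi(W_J\backslash\cs_n),$$
whose differential is given by the projections, taken with these signs.

\begin{lm}\label{sort}
The complex $K_I$ has no cohomology in positive degrees.
\end{lm}

\pr Let $\theta_J:\cs_n\to\cs_n$ send $w$ to the unique shortest element of $W_Jw$, and write $\theta_i$ for $\theta_{\{i\}}$. Each $\theta_i$ either fixes or shortens a given permutation, and $w$ is shortest in $W_Jw$ exactly when it is fixed by all $\theta_i$ with $i\in J$. Hence $\theta_J$ is a high power of $\prod_{i\in J}\theta_i$. Let $\mathcal H$ be the finite monoid of maps generated by the $\theta_i$. It is the $0$-Hecke monoid, and the filtration below is familiar from its representation theory, see \cite{No79}.

For an $\mathcal H$-module $N$, let $K(N)$ be the complex $\bigoplus_{J\subseteq I}\theta_JN$, with the differentials $\epsilon(J,i)\theta_{J\cup i}$. The $\theta_J$ are idempotent, so $K$ is an exact functor of $N$. The map $\theta_J$ is the projection onto $W_J\backslash\cs_n$ followed by a right inverse of this projection. Therefore $K_I\cong K(M)$ for $M=\Psi(\cs_n)$.

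Enumerate $\mathcal H$ as $x_1,x_2,\dots$ so that $\sum_w\operatorname{length}(x_a(w))$ increases weakly with $a$. Then $\theta_ix_a$ is either $x_a$ or an earlier element. The subgroups $M_a=x_1M+\dots+x_aM$ thus form a finite filtration of $M$ by submodules, and on $N=M_a/M_{a-1}$ each $\theta_i$ acts as $1$ or as $0$. It remains to treat such a module $N$.

Let $A$ be the set of those $i\in I$ which act as $1$. Then $\theta_JN=N$ if $J\subseteq A$, and $\theta_JN=0$ otherwise. If $A$ is empty, $K(N)$ is concentrated in degree $0$. If $i\in A$, then the components $J\to J\cup i$ of the differential exhibit $K(N)$, up to a shift, as the mapping cone of an isomorphism. So $K(N)$ is acyclic. \qed

\subsection{Proof of Theorem \ref{vanish}}

Filter $C^*(\Psi)$ by the codimension of the least cell of a simplex. The graded piece for codimension $c$ is a direct sum over the orbits of cells $\sigma$ of this codimension. The summand of $\sigma$ is the cellular cochain complex of the pair
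$$\bigl(\Delta(P_{\geq\sigma})/\cs_{\rho_\sigma},\ \Delta(P_{>\sigma})/\cs_{\rho_\sigma}\bigr)$$
with constant coefficients $\Psi(L(\rho_\sigma))$. By Lemma~\ref{link}, its cohomology is the compactly supported cohomology of $\R^c$, that is, one copy of the coefficient group in degree $c$. Moreover, an element $x$ of this group is represented, up to sign, by the cochain with value $x$ on any single $c$-simplex of the quotient. Consequently $H^*(\Psi)$ is the cohomology of a complex
$$E^c=\bigoplus_{|I|+|J|=c}\Psi(W_J\backslash\cs_n),$$
with one summand for each cell $\sigma_{I,J}$.

To find the differential, represent $x$ on the orbit of a chain $\sigma<\sigma_1<\dots<\sigma_c$. The coboundary of this cochain is supported on the orbits of the chains $\sigma'<\sigma<\sigma_1<\dots<\sigma_c$. Different cells $\sigma'$ give different orbits, since the stabilizer of $\sigma$ fixes all cells below $\sigma$. So each $\sigma'<\sigma$ of codimension $c+1$ contributes the projection of $x$ to the summand of its orbit, with a sign which does not depend on $x$ or $\Psi$.

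Such a cell $\sigma'<\sigma_{I,J}$ either has fewer columns, or equals $\sigma_{I,J\cup i}$ with $i\in I\setminus J$. Filter $E^*$ by $|I|$. The graded pieces are sums of the complexes $K_I$, with degrees raised by $|I|$. Here \eqref{signs} holds because these pieces are complexes for the constant functor $\Z$. By Lemma~\ref{sort}, they have cohomology only in the degrees $|I|\leq n-1$. \qed

\section{Construction of the algorithm}\label{s4}

\subsection{The Euler class}

For a space $F$, let $\susp F$ be the unreduced suspension, with points $[x,u]$ for $x\in F$ and $0\leq u\leq1$. We call its poles $\mathbf0$ and $\mathbf1$, and take $\mathbf0$ as the base point. Let $\Gamma$ be the pointed space of sections over $T$ of the functor $S\mapsto S^{2n}\wedge\susp\Phi_g(S)$, topologized by uniform convergence on the closed simplices.

\begin{df}
The {\bf Euler class} $e\in\pi_{2n}(\Gamma)$ is represented by the map which sends $y\in S^{2n}$ to the section $t\mapsto y\wedge\mathbf1$.
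\end{df}

\begin{prop}\label{desusp}
Assume that $g\geq3$ and $2g-2\geq n$. If $e=0$, then $\Phi_g$ has a section over $T$.
\end{prop}

\pr Write $\Phi=\Phi_g$. A null-homotopy of $e$ is a section of the functor $S\mapsto\Phi(S)^{(2n)}$ from Theorem~\ref{freud}. Replacing this functor by a mapping cylinder, we obtain a section $s$ of a functor $\Phi'\supseteq\Phi$, such that all pairs $(\Phi'(S),\Phi(S))$ are $(2g-3)$-connected. Since $\Phi(S)$ is simply connected, the groups $\Psi_j(S)=\pi_j(\Phi'(S),\Phi(S))$, for $j\geq3$, do not depend on a base point and form a functor $\Psi_j$.

We deform $s$ into $\Phi$ skeleton by skeleton. A deformation may be chosen freely on one simplex of each orbit, because the stabilizer acts trivially on the simplex and on its target. It extends over the higher simplices by the homotopy extension property. The $(2g-3)$-skeleton can be deformed into $\Phi$ by connectivity.

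Now let $j\geq2g-2$, and suppose that $s$ takes the $(j-1)$-skeleton into $\Phi$. The maps $s_c$ on the $j$-simplices define a cochain $o\in C^j(\Psi_j)$. It is a cocycle by the homotopy addition theorem, applied in the target of each $(j+1)$-simplex. As $j\geq n$, Theorem~\ref{vanish} gives $o=\delta a$ for some cochain $a$.

Deform $s$ on each $(j-1)$-simplex $c$, relative to its boundary, by a homotopy which ends in $\Phi$ and represents $a(c)$ with the appropriate orientation. This replaces $o$ by $o-\delta a=0$. Each $j$-simplex can then be pushed into $\Phi$ relative to its boundary. The complex $T$ is finite, so the process terminates. \qed

\subsection{Multiplication of polynomials as a transfer}

The map $\C^n/Y\to\C^n/\cs_n$ is ramified, so the transfer of a covering is not available. For Young subgroups there is a substitute, because both quotients are affine spaces.

\begin{prop}\label{transfer}
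Let $Y$ be a Young subgroup of index $m$ in $\cs_n$. If $\Phi_g$ has a $Y$-section over $T$, then $m\,e=0$.
\end{prop}

\pr Let $B_1,\dots,B_k$ be the blocks of $Y$. Factor $\chi$ as $\mu\circ\chi_Y$, where $\chi_Y(z)$ is the tuple of polynomials $\prod_{i\in B_a}(x-z_i)$, and $\mu:\C^n\to\C^n$ multiplies the members of such a tuple. The map $\mu$ is proper and holomorphic, and its general fiber has $m$ points. It therefore extends to a self-map of $S^{2n}=\C^n\cup\{\infty\}$ of degree $m$.

\smallskip
\noindent{\bf Step 1: Choice of scales.} The image under $b$ of a closed simplex lies in the union of the cells of the corresponding chain. By compactness there is an $r>0$, such that for all $t\in T$
\begin{equation}\label{sep}
|b(t)_i-b(t)_j|\geq3r\quad\text{whenever $i$ and $j$ lie in different blocks of }\rho(t).
\end{equation}
By continuity of the roots there is a $\delta>0$, such that $|\chi(z)-\chi(b(t))|<\delta$ implies $\|\gamma z-b(t)\|<r$ for some $\gamma\in\cs_n$. Put
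$$\Omega=\{(t,y)\in T\times\C^n\mid|\mu(y)-\chi(b(t))|<\delta\}.$$
By Lemma~\ref{pull} we have a $Y$-section $s$ of $\Phi_g$ over $\C^n_r$.

\smallskip
\noindent{\bf Step 2: A section over $\Omega$.} Given $(t,y)\in\Omega$, choose $z\in\chi_Y^{-1}(y)$ and $\gamma$ with $\|\gamma z-b(t)\|<r$. By \eqref{sep} we have $\rho_r(\gamma z)\leq\rho(t)$. Let $\tilde s(t,y)$ be the projection of $\gamma s(z)$ to $\Phi_g(L(\rho(t)))$.

Any other choice has the form $(hz,\gamma')$ with $h\in Y$. It replaces $\gamma s(z)$ by $\beta\gamma s(z)$, where $\beta=\gamma'h\gamma^{-1}$. Both $\gamma z$ and $\beta\gamma z$ are within $r$ of $b(t)$, so $\|\beta b(t)-b(t)\|<2r$. By \eqref{sep} we get $\beta\in\cs_{\rho(t)}$, and $\beta$ acts trivially on $L(\rho(t))$. Thus $\tilde s$ is well defined. It is $\cs_n$-equivariant in $t$.

The projection of $\tilde s$ to $\Phi_g(L(\rho))$ is continuous on the part of $\Omega$ where $t\in T_\rho$. Indeed, $\chi_Y$ is a proper surjection, so this can be checked in the variables $(t,z)$, and there $\gamma$ can be taken locally constant.

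\smallskip
\noindent{\bf Step 3: The null-homotopy.} Let $\kappa:S^{2n}\to S^{2n}$ be a map of degree one which sends the complement of the open $\delta$-ball about $0$ to the base point. Put
$$v(t,y)=\kappa\bigl(\mu(y)-\chi(b(t))\bigr).$$
For $0\leq u\leq1$, send $(t,y)\in\Omega$ to $v(t,y)\wedge[\tilde s(t,y),u]$, and send all other points of $T\times S^{2n}$ to the base point. Since the joins are compact and $v$ is the base point outside $\Omega$, this defines a homotopy of pointed maps $S^{2n}\to\Gamma$. It leads from the constant map to $v\wedge\mathbf1$.

Finally, shrink the $\cs_n$-invariant vector $\chi(b(t))$ linearly to $0$. This deforms $v\wedge\mathbf1$ to $\kappa(\mu(y))\wedge\mathbf1$, which represents $m\,e$. \qed

\begin{thm}\label{section}
For $g=n-D(n)+1$ the functor $\Phi_g$ has a section over $T$.
\end{thm}

\pr If $D(n)=1$, apply Proposition~\ref{young} with a single block. Otherwise $n\geq6$, and $D(n)\leq\log_2(n+1)\leq n/2$. Hence $2g-2\geq n$ and $g\geq4$.

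For a prime $p$, split $[n]$ into $D_p(n)$ blocks whose sizes are powers of $p$, following the expansion of $n$ in base $p$. Let $Y_p$ be the Young subgroup of this partition. By Legendre's formula, $p$ divides $a!$ exactly $(a-D_p(a))/(p-1)$ times, so the index of $Y_p$ is prime to $p$. Since $n-D_p(n)+1\leq g$, Propositions~\ref{young} and~\ref{transfer} show that this index annihilates $e$. This holds for every $p$, so $e=0$. Now apply Proposition~\ref{desusp}. \qed

\subsection{From sections to algorithms}

\begin{prop}\label{alg}
If $\Phi_g$ has a section over $T$, then $\tau(n,\varepsilon)\leq g-1$ for every $\varepsilon>0$.
\end{prop}

\pr Choose $r$ with $(n+2)r<\varepsilon$, and let $s$ be a section over $\C^n_r$. Its weights $w_1,\dots,w_g$ are continuous and invariant, hence they are continuous functions of $f=\chi(z)$. On the open set $U_i=\{f\mid w_i(f)>0\}$ we have the label $s_i(z)\in L(\rho_r(z))$ of color $i$. By equivariance, the set
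$$A_i(f)=\{z\ell\mid\ell\in s_i(z)\}\subseteq\chi^{-1}(f)$$
depends only on $f$. Its diameter is less than $nr$.

Let $f_0=\chi(z_0)\in U_i$ and $\ell\in s_i(z_0)$. For $z$ close to $z_0$ we have $\rho_r(z)\geq\rho_r(z_0)$. The continuity condition, applied to each of the finitely many partitions $\rho\geq\rho_r(z_0)$, shows that $s_i(z)$ is the projection of $s_i(z_0)$, so that $\ell\in s_i(z)$. Therefore, for all $f$ near $f_0$, the constant vector $z_0\ell$ is within $(n+1)r$ of every point of $A_i(f)$. This condition on a vector is convex. A partition of unity thus gives a continuous map $\varphi_i:U_i\to\C^n$, such that $\varphi_i(f)$ is within $(n+1)r$ of every point of $A_i(f)$.

By the Weierstrass theorem, choose a real polynomial $h_i$ which is within $1/4g$ of $w_i$ on $Q$. Choose also a real polynomial map $\psi_i$ which is within $r$ of $\varphi_i$ on the compact set $\{f\in Q\mid w_i(f)\geq1/4g\}$.

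The algorithm tests $h_i(f)\geq1/2g$ for $i=1,\dots,g-1$ in turn, and prints $\psi_i(f)$ at the first success. If all tests fail, it prints $\psi_g(f)$. A success implies $w_i(f)\geq1/4g$, and failure of all tests implies $w_g(f)>1/4$. In either case the error is less than $\varepsilon$. \qed

\section{The genus of the open strata}\label{s5}

\subsection{Reduction to Sylow subgroups}

For a free action the argument of Section~\ref{s4} simplifies and applies to any finite group.

\begin{thm}\label{sylow}
Let $G$ be a finite group, let $g\geq3$, and let $X$ be a finite free $G$-CW complex of dimension at most $2g-3$. Assume that for every prime $p$ there are a Sylow $p$-subgroup $H$ and an $H$-map $X\to G^{*g}$. Then there is a $G$-map $X\to G^{*g}$.
\end{thm}

\pr Put $F=G^{*g}$ and $B=X/G$. Consider
$$\mathcal E=\operatorname{colim}_k\ \pi_k\operatorname{Map}_G(X,S^k\wedge\susp F),$$
and let $e\in\mathcal E$ be the class of $(x,y)\mapsto y\wedge\mathbf1$. The smash product makes $\mathcal E$ a module over the stable cohomotopy ring $\pi^0_s(B)$. If $e=0$, there is a $G$-map $X\to F^{(k)}$ for some $k$. By Theorem~\ref{freud} and the bound on the dimension of the free complex $X$, it lifts up to homotopy to a $G$-map $X\to F$. So it suffices to prove that $e=0$.

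Let $s:X\to F$ be an $H$-map and $m=[G:H]$. Choose an embedding $\iota:X/H\to\R^k$ and a $\delta>0$, such that distinct points in a fiber of $X/H\to B$ have images more than $2\delta$ apart. For $x\in X$ and $y\in\R^k$ there is at most one coset $H\gamma$ with $|y-\iota(H\gamma x)|<\delta$. If it exists, put
$$v(x,y)=\kappa\bigl(y-\iota(H\gamma x)\bigr),\qquad\tilde s(x,y)=\gamma^{-1}s(\gamma x),$$
where $\kappa:S^k\to S^k$ is a collapse map as before. Otherwise let $v(x,y)$ be the base point.

The map $v$ is $G$-invariant and has degree $m$ for each $x$, while $\tilde s$ is $G$-equivariant. The homotopy $v\wedge[\tilde s,u]$ shows that $v\cdot e=0$, where $v$ is regarded as an element of $\pi^0_s(B)$. The element $v-m$ vanishes on the $0$-skeleton of the finite complex $B$, hence it is nilpotent. It follows that a power of $m$ annihilates $e$. For every $p$ we can take $m$ prime to $p$, so $e=0$. \qed

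\subsection{Proof of Theorem \ref{strata}}

Write $G=G_\lambda$ and $c_p=\sum_i(m_i-D_p(m_i))$, and let $g$ be the number \eqref{genus}. For a prime $p$, split each of the $k$ groups of points, of sizes $m_i$, into $D_p(m_i)$ blocks whose sizes are powers of $p$. Let $q_1,\dots,q_a$ be the sizes of all these blocks, so that $\sum_j(q_j-1)=c_p$. If $H_j$ is a Sylow $p$-subgroup of $\cs_{q_j}$, then $H=\prod_jH_j$ is a Sylow $p$-subgroup of $G$.

There are $H$-maps in both directions between $F(\R^d,l)$ and $X_p=\prod_jF(\R^d,q_j)$. One forgets the conditions between different blocks, and the other places the blocks in disjoint balls. In the same way, there are $G$-maps in both directions between $F(\R^d,l)$ and $\prod_iF(\R^d,m_i)$.

\smallskip
\noindent{\bf The lower bound.} If the genus is $g'$, then the classifying map $X_p/H\to BH$ factors through the complex $G^{*g'}/H$, of dimension $g'-1$. By Theorem~\ref{conf}(2) and the K\"unneth formula, this map is nonzero on mod $p$ cohomology in degree $(d-1)c_p$. So $g'\geq(d-1)c_p+1$ for every $p$.

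\smallskip
\noindent{\bf The upper bound.} By Theorem~\ref{conf}(1) we may replace $\prod_iF(\R^d,m_i)$ by a finite free $G$-CW complex $X$ of dimension $(d-1)\sum_i(m_i-1)$. Likewise $X_p$ is equivalent to a free $H$-complex of dimension $(d-1)c_p\leq g-1$. Since $G^{*g}$ is $(g-2)$-connected, there are $H$-maps $X\to X_p\to G^{*g}$.

If $\dim X\leq g-1$, connectivity also gives a $G$-map $X\to G^{*g}$. This includes the case where all $m_i$ belong to $\{1,3\}$, since then $(d-1)c_3=\dim X$.

In the remaining case we use the inequality $m-1\leq2(m-D_2(m))$, which is strict unless $m\in\{1,3\}$. It yields $\dim X<2(d-1)c_2\leq2g-2$. Thus $g\leq\dim X\leq2g-3$. In particular $g\geq3$, and Theorem~\ref{sylow} applies. \qed

\subsection{Proof of Theorem \ref{main}}

The upper bound follows from Theorem~\ref{section} and Proposition~\ref{alg}.

For the lower bound we recall Smale's argument. By Theorem~\ref{conf}(1) there is a compact invariant set $X\subset F(\C,n)$ which receives an equivariant map from $F(\C,n)$. After scaling we may assume that $\chi(X)\subseteq Q$. By Theorem~\ref{strata}, the covering $X\to\chi(X)$ has genus $n-D(n)+1$. Take $\varepsilon$ so small that any two coordinates of any point of $X$ are more than $2\varepsilon$ apart.

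An $\varepsilon$-algorithm with $\tau$ branching nodes has $\tau+1$ leaves, and the output at each leaf is a rational function of the input. The set of those $f\in\chi(X)$ for which this function is defined and lies within $\varepsilon$ of a point of $\chi^{-1}(f)$ is open in $\chi(X)$. Taking the nearest point of $\chi^{-1}(f)$ gives a continuous section over this set. The $\tau+1$ sets so obtained cover $\chi(X)$, hence $\tau\geq n-D(n)$. \qed

\subsection{Remarks}

\noindent 1. The proof shows that an optimal algorithm exists, and that it needs no divisions. It gives no useful bound on the degrees of the polynomials $h_i$ and $\psi_i$.

\smallskip
\noindent 2. We have not determined the number of branchings needed to find a single root. Proposition~\ref{desusp} requires more than $n/2$ colors, so the method cannot detect smaller values.

\smallskip
\noindent 3. Theorem~\ref{main} concerns the closed stratum of type $(1^n)$, and Theorem~\ref{strata} concerns all open strata. For the other closed strata, the resonances of $\lambda$ studied in \cite[Chapter 1]{Ko01} create additional monodromy, and we leave their complexity open.

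\appendix
\section{Topological tools}

For a space $F$ and $k\geq1$, let $F^{(k)}$ be the space of paths in $\Omega^k(S^k\wedge\susp F)$ which lead from the constant map to the map $y\mapsto y\wedge\mathbf1$. There is a natural map $F\to F^{(k)}$, sending $x$ to the path $u\mapsto(y\mapsto y\wedge[x,u])$.

\begin{thm}[Freudenthal]\label{freud}
If $F$ is a $(g-2)$-connected finite complex and $g\geq3$, then the map $F\to F^{(k)}$ is $(2g-3)$-connected.
\end{thm}

This is the suspension theorem. Indeed, collapsing one segment $\{x_0\}\times[0,1]$ in $\susp F$ identifies our map, up to homotopy equivalence, with the standard map $F\to\Omega^{k+1}(S^{k+1}\wedge F)$.

\begin{thm}[see \cite{BZ14}, and also \cite{Va88,KHA14}]\label{conf}
Let $d\geq2$ and $m\geq1$.
\begin{enumerate}
\item[(1)] The space $F(\R^d,m)$ is $\cs_m$-homotopy equivalent to a finite free $\cs_m$-CW complex of dimension $(d-1)(m-1)$.
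\item[(2)] If $m$ is a power of a prime $p$ and $H$ is a Sylow $p$-subgroup of $\cs_m$, then the classifying map $F(\R^d,m)/H\to BH$ is nonzero on cohomology with coefficients in $\Z/p$, in degree $(d-1)(m-1)$.
\end{enumerate}
\end{thm}

Part (2) is usually stated as follows: the Euler class of $d-1$ copies of the standard $(m-1)$-dimensional representation of $\cs_m$ is nonzero modulo $p$ on $F(\R^d,m)/\cs_m$, with coefficients twisted by the orientation character. Restriction to $H$ is injective by the transfer, and it makes the twist trivial modulo $p$.

\begin{thebibliography}{DPS04}

\bibitem[Ar70]{Ar70} V.\,I. Arnol'd, {\it On some topological invariants of algebraic functions}, Trans. Moscow Math. Soc. 21 (1970), 30--52.

\bibitem[Aro06]{Aro06} G. Arone, {\it A note on the homology of $\Sigma_n$, the Schwartz genus, and solving polynomial equations}, Contemp. Math. 399 (2006), 1--10.

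\bibitem[BZ92]{BZ92} A. Bj\"orner, G.\,M. Ziegler, {\it Combinatorial stratification of complex arrangements}, J. Amer. Math. Soc. 5 (1992), 105--149.

\bibitem[BLZ15]{BLZ15} P.\,V.\,M. Blagojevi\'c, W. L\"uck, G.\,M. Ziegler, {\it Equivariant topology of configuration spaces}, J. Topol. 8 (2015), 414--456.

\bibitem[BZ14]{BZ14} P.\,V.\,M. Blagojevi\'c, G.\,M. Ziegler, {\it Convex equipartitions via equivariant obstruction theory}, Israel J. Math. 200 (2014), 49--77.

\bibitem[CJ98]{CJ98} M. Crabb, I. James, {\it Fibrewise Homotopy Theory}, Springer, 1998.

\bibitem[DPS04]{DPS04} C. De Concini, C. Procesi, M. Salvetti, {\it On the equation of degree 6}, Comment. Math. Helv. 79 (2004), 605--617.

\bibitem[FN62]{FN62} R. Fox, L. Neuwirth, {\it The braid groups}, Math. Scand. 10 (1962), 119--126.

\bibitem[Fu70]{Fu70} D.\,B. Fuchs, {\it Cohomology of the braid group mod 2}, Funct. Anal. Appl. 4 (1970), 143--151.

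\bibitem[Ka09]{Ka09} R.\,N. Karasev, {\it The genus and the category of configuration spaces}, Topology Appl. 156 (2009), 2406--2415.

\bibitem[KHA14]{KHA14} R. Karasev, A. Hubard, B. Aronov, {\it Convex equipartitions: the spicy chicken theorem}, Geom. Dedicata 170 (2014), 263--279.

\bibitem[KV11]{KV11} R. Karasev, A. Volovikov, {\it Configuration-like spaces and coincidences of maps on orbits}, Algebr. Geom. Topol. 11 (2011), 1033--1052.

\bibitem[KW07]{KW07} J.\,R. Klein, E.\,B. Williams, {\it Homotopical intersection theory I}, Geom. Topol. 11 (2007), 939--977.

\bibitem[Ko01]{Ko01} D.\,N. Kozlov, {\it Trends in Topological Combinatorics}, Habilitationsschrift, Bern, 2001; arXiv:math/0507390.

\bibitem[No79]{No79} P.\,N. Norton, {\it 0-Hecke algebras}, J. Austral. Math. Soc. Ser. A 27 (1979), 337--357.

\bibitem[Oz87]{Oz87} M. \"Ozaydin, {\it Equivariant maps for the symmetric group}, preprint, University of Wisconsin--Madison, 1987.

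\bibitem[Sc66]{Sc66} A.\,S. Schwarz, {\it The genus of a fiber space}, Amer. Math. Soc. Transl. (2) 55 (1966), 49--140.

\bibitem[Sm87]{Sm87} S. Smale, {\it On the topology of algorithms, I}, J. Complexity 3 (1987), 81--89.

\bibitem[Va88]{Va88} V.\,A. Vassiliev, {\it Cohomology of braid groups and the complexity of algorithms}, Funct. Anal. Appl. 22 (1988), 182--190.

\bibitem[Va94]{Va94} V.\,A. Vassiliev, {\it Complements of Discriminants of Smooth Maps: Topology and Applications}, revised edition, Amer. Math. Soc., 1994.

\end{thebibliography}

\end{document}
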